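# The limits of first-order methods for nonconvex penalized regression in high dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** The oracle estimator is a local minimum of nonconvex penalized least squares under weak conditions, but this does not say when an algorithm can reach it. We settle the question for Gaussian designs and for all procedures that access the design through matrix–vector products, with unrestricted computation between products. For any bounded parameter set and any covariance, the best attainable prediction error is governed by the largest solution of $x=\sigma^2+R(x/n)$, where $R$ is the minimax risk of the corresponding denoising problem. A number of products logarithmic in the signal-to-noise ratio attains this value. Up to the same logarithm, improving on it takes order $n$ products, the cost of reading the whole matrix. No complexity assumption is used. For $q$-sparse regression with independent covariates, the oracle model can be identified above the sample size $pM(q/p)$ and not below it, where $M$ is the minimax risk for sparse normal means. Below this threshold no penalty or tuning rule helps, nor do exponentially many restarts. We also prove that Bayes approximate message passing is optimal among first-order methods with linearly many iterations, where earlier results allowed a bounded number.

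## 1. Introduction

When a regression has many covariates and only a few of them matter, a standard way to select them is to minimize

$$
(2n)^{-1}\|y-X\beta\|^2+\sum_{j=1}^p p_\lambda(|\beta_j|). \tag{1.1}
$$

Folded concave penalties such as SCAD [Fan and Li (2001)] and MCP [Zhang (2010)] avoid the bias of the Lasso. Their target is the oracle estimator, the least squares fit on the true model. It is a local minimum of (1.1) under weak conditions [Kim, Choi and Oh (2008)], but there may be many others.

Wang, Kim and Li (2013) divided the search for the right minimum into two problems: computing a solution path that contains it, and choosing the tuning parameter along that path. They solved both under a restricted eigenvalue condition, using a calibrated concave–convex (CCCP) algorithm and a high-dimensional BIC. Further sufficient conditions were given by Fan, Xue and Zou (2014), Loh and Wainwright (2017) and Feng and Zhang (2019). For a Gaussian design with $q$ active variables, such conditions require $n$ to exceed a large multiple of $q\log(p/q)$. Exhaustive search can succeed with far fewer observations. Can a better penalty, initial value or tuning rule close this gap?

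The known negative results give partial answers. Some concern worst-case designs and rest on complexity assumptions [Zhang, Wainwright and Jordan (2014), Gao and Aragam (2025)]. For Gaussian designs there are barriers for convex penalties [Celentano and Montanari (2022)], local search [Gamarnik and Zadik (2022)] and low-degree tests [Bandeira et al. (2022)].

The closest work is that of Celentano, Montanari and Wu (2020) and Montanari and Wu (2024). They proved that Bayes approximate message passing (AMP) is optimal among first-order methods when $n/p$ converges, the updates are Lipschitz, and the number of iterations stays fixed as $n\to\infty$. This leaves open that another method does better after $\log n$ or $\sqrt n$ iterations. The optimality of AMP among efficient algorithms is listed as an open question by Maleki et al. (2026).

We determine what can be achieved with up to a constant times $n$ matrix–vector products. The updates, the parameter set, the covariance and the dimension are arbitrary. The answer is a fixed point of the minimax denoising risk. Donoho, Johnstone and Montanari (2013) showed that denoising risk predicts the phase transitions of AMP algorithms. Our theorem shows that it also limits every competing first-order procedure. In particular, it gives the sharp sample size at which such procedures can identify the oracle model.

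The main new step converts any successful regression procedure into a denoiser. We simulate its entire run from one noisy observation of the coefficients and a guess of a few numbers per product. The proof uses the Gaussian conditioning of Bolthausen (2014) and Bayati and Montanari (2011), with orthogonalized queries as in Montanari and Wu (2024). Query lower bounds for other problems were proved by Simchowitz, El Alaoui and Recht (2018), who also use a $\chi^2$ change of measure, and by Braverman et al. (2020). Our use of reverse hypercontractivity follows Liu, van Handel and Verdú (2020).

Section 2 defines the class of procedures and the algorithm that attains the bound. Section 3 states the results. Section 4 returns to local minima and tuning, and Section 5 contains the proofs.

## 2. First-order procedures

### 2.1. Notation and setup

We observe

$$
y=X\beta^*+\varepsilon, \tag{2.1}
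$$

where $X$ is $n\times p$, its rows have covariance $\Sigma$, and the errors have variance $\sigma^2$. Let $A_0$ be the support of $\beta^*$. The prediction error of an estimate $b$ is

$$
\mathrm{PE}(b)=\sigma^2+(b-\beta^*)^T\Sigma(b-\beta^*).
$$

Suppose that $\beta^*$ lies in a set $\mathcal B$. Put

$$
\theta=\Sigma^{1/2}\beta^*,\qquad \Theta=\Sigma^{1/2}\mathcal B,\qquad \Gamma=1+\sup_{\theta\in\Theta}\|\theta\|^2/\sigma^2 .
$$

A *denoiser* is a measurable map $f:\mathbb R^p\to\mathbb R^p$, possibly randomized. With $Z\sim N(0,I_p)$, define

$$
R(v)=\inf_f\sup_{\theta\in\Theta}E\|f(\theta+\sqrt v\,Z)-\theta\|^2,\qquad \Psi(x)=\sigma^2+R(x/n). \tag{2.2}
$$

Both functions are nondecreasing, since noise can be added to an observation.

For sparse problems we also need the scalar minimax risk

$$
M(\epsilon)=\inf_f\ \sup_{\pi(\{0\})\ge1-\epsilon}E\{f(B+Z_1)-B\}^2,
$$

where $B\sim\pi$ and $Z_1\sim N(0,1)$ are independent. The function $M$ is continuous and equals the largest Bayes risk over these priors. It satisfies $M(\epsilon)\sim2\epsilon\log(1/\epsilon)$ as $\epsilon\to0$ [Donoho and Johnstone (1994)]. We write $n^*=pM(q/p)$, and $a\succ b$ means $a/b\to\infty$.

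### 2.2. The class of procedures

**Definition 2.1.** A *procedure with $T$ products* receives $y$ and may use internal randomness. In each of $T$ steps it either chooses $a\in\mathbb R^p$ and receives $Xa$, or chooses $b\in\mathbb R^n$ and receives $X^Tb$. Its choices and output are arbitrary measurable functions of what it has seen. It may know $\Sigma$, $\sigma$ and $\mathcal B$.

A gradient of the least squares loss costs two products. The class therefore contains proximal gradient methods for any penalty, AMP, conjugate gradients, Langevin sampling and CCCP with any of these as inner solver. Products with subsets of the rows are allowed, so cross-validation is included.

A column of $X$ and its inner products with all other columns cost two products. Hence coordinate descent or homotopy for the convex subproblems of CCCP costs $2K+1$ products if at most $K$ variables are ever active, whatever the number of sweeps and tuning parameters. Marginal screening to $K$ variables followed by exhaustive search costs $K+1$ products. Finally, $n$ products reveal $X$.

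### 2.3. A calibrated denoising algorithm

The following algorithm is an orthogonalized form of AMP [compare Berthier, Montanari and Nguyen (2020)]. We describe it for $\Sigma=I$; in general, replace $X$ by $X\Sigma^{-1/2}$. Its inputs are $\eta\in(0,1/4]$, noise levels $v_0,\dots,v_{k-1}$ and denoisers $F_0,\dots,F_{k-1}$.

Set aside $k$ calibration blocks of $\lfloor\eta n/(4k)\rfloor$ rows each. Call the remaining $m$ rows $(X_\circ,y_\circ)$. Start with subspaces $U=\{0\}\subset\mathbb R^p$ and $V=\{0\}\subset\mathbb R^m$. For $t=0,\dots,k-1$:

1. In calibration block $t$, compute the least squares estimate $\tilde\theta_t$ over $U$ and its residual mean square $\tilde\tau_t^2$.
2. Let $\tilde\xi_t$ be the component of $(y_\circ-X_\circ\tilde\theta_t)/\tilde\tau_t^2$ orthogonal to $V$. Put $\tilde w_t=\|\tilde\xi_t\|$ and $b_t=\tilde\xi_t/\tilde w_t$. Let $g_t$ be the component of $X_\circ^Tb_t$ orthogonal to $U$, and add $b_t$ to $V$.
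3. With $\gamma_t=\sum_{j\le t}\tilde w_j^2$ and a fresh $Z_t\sim N(0,I_p)$, form
$$
z_t=\gamma_t^{-1}\sum_{j\le t}\tilde w_j(g_j+\tilde w_j\tilde\theta_j)+(v_t-\gamma_t^{-1})_+^{1/2}Z_t .
$$
4. Put $\hat\theta_{t+1}=F_t(z_t)$, add it to $U$, and compute its product with $X$.

If step 2 or 4 yields no new direction, use an arbitrary new one. The algorithm uses $2k$ products and outputs $\hat\theta_k$.

## 3. Theoretical properties

We use the following conditions.

- **(A1)** The rows of $X$ are independent $N(0,\Sigma)$ with $\Sigma$ positive definite, and $\varepsilon\sim N(0,\sigma^2I_n)$ is independent of $X$, with $\sigma>0$.
- **(A2)** The set $\mathcal B$ is nonempty and bounded.
- **(A3)** $\Sigma=I$, $q\to\infty$, $q/p\to\epsilon_0\in[0,1)$, $n^*/n\to\kappa\in(0,\infty)$ and $\liminf n/q>1$.
- **(A4)** The minimal signal satisfies $d_*\succ\sigma\sqrt{\log p/n}$ and $\log(qd_*^2/\sigma^2)=o(n)$.

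**Remark 1.** Conditions (A3) and (A4) are used only for sparse regression. They cover proportional dimension and, when $\epsilon_0=0$, ultra-high dimension. In the latter case $n^*\sim2q\log(p/q)$.

### 3.1. The optimal prediction error

The basic tool compares regression with denoising.

**Lemma 3.1.** *Assume (A1) and (A2). Let $1\le T<n$, $x>\sigma^2$, $0<\eta<1$ and $v=x/\{(1+\eta)n\}$. For every procedure with $T$ products there is a randomized denoiser $f$ such that, for all $\theta\in\Theta$,*

$$
P\{\mathrm{PE}(\hat\beta)\le x\}\le\Big(\frac{2n\Gamma}{\eta T}\Big)^{CT}
P\big\{\|f(\theta+\sqrt vZ)-\theta\|^2\le x-\sigma^2+\eta\sigma^2\big\}^{1/2}+2e^{-\eta^2n/8},
$$

*where $C$ is a universal constant.*

The main theorem is nonasymptotic and places no restriction on $p$.

**Theorem 3.2.** *Assume (A1) and (A2), and let $0<\epsilon<1$ and $x>\sigma^2$. There are constants $c,C>0$, depending only on $\epsilon$, with the following properties.*

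*(1) Suppose that $n\ge C$ and $\Psi((1-\epsilon)x)\ge(1+\epsilon)x$. Then every procedure with $1\le T\le cn/\log(2\Gamma)$ products satisfies*

$$
\inf_{\beta^*\in\mathcal B}P\{\mathrm{PE}(\hat\beta)\le x\}\le e^{-cn}.
$$

*(2) Suppose that $n\ge C\log^4(2\Gamma)$ and $\Psi((1+\epsilon)u)\le(1-\epsilon)u$ for all $u\ge x$. Then the algorithm of Section 2.3, with suitable inputs, uses at most $C\log(2\Gamma)$ products and satisfies*

$$
\inf_{\beta^*\in\mathcal B}P\{\mathrm{PE}(\hat\beta)\le x\}\ge1-\exp\{-cn/\log^3(2\Gamma)\}.
$$

**Remark 2.** Suppose that $\mathcal B$ is star-shaped about $0$, as is any set of sparse vectors intersected with a centered ball. By scaling, $R(v)/v$ is then nonincreasing, so $\Psi$ has a unique fixed point $x^*\le\sigma^2\Gamma$. Moreover, $\Psi(u)/u-1$ has the sign of $x^*-u$ and modulus at least $\sigma^2|1/u-1/x^*|$. For bounded $\Gamma$ and any fixed $\delta>0$, a bounded number of products therefore attains $(1+\delta)x^*$, while $(1-\delta)x^*$ requires order $n$ products.

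**Remark 3.** Some dependence on $\Gamma$ is unavoidable in part (1). If $\mathcal B$ is finite and $\sigma=0$, a single row identifies $\beta^*$. In part (2), the denoisers for a general $\mathcal B$ may be expensive to compute. For sparse regression they act coordinatewise, and the algorithm is fast.

### 3.2. Identifying the oracle estimator

We first record the optimal prediction error for sparse vectors.

**Corollary 3.3.** *Assume (A1) and (A3). Let $\mathcal B=\{\beta:\|\beta\|_0\le q,\ \|\beta\|^2\le\rho\sigma^2\}$ and $x=t\sigma^2$, with $\rho$ and $t>1$ fixed. If $t(1-\kappa)<1$ and $\rho$ is large enough, the conclusion of Theorem 3.2(1) holds for large $n$. If $t(1-\kappa)>1$, the conclusion of Theorem 3.2(2) holds for large $n$.*

Thus the optimal value, as $\rho$ grows, is $\sigma^2/(1-\kappa)$ for $\kappa<1$ and is infinite for $\kappa\ge1$. The same threshold governs the oracle property. Let

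$$
\mathcal B_L=\{\beta:\|\beta\|_0\le q,\ \ d_*\le|\beta_j|\le Ld_*\text{ whenever }\beta_j\ne0\}.
$$

**Theorem 3.4.** *Assume (A1), (A3) and (A4).*

*(1) If $\kappa<1$, then for every fixed $L$ there is a procedure with $O(\log\log q)$ products whose selected model $\hat A$ satisfies*

$$
\inf_{\beta^*\in\mathcal B_L}P(\hat A=A_0)\to1 .
$$

*It uses polynomially many arithmetic operations and evaluations of one univariate function.*

*(2) If $\kappa>1$, there are constants $L,c>0$ such that, for large $n$, every procedure with at most $cn/\log(qd_*^2/\sigma^2)$ products satisfies*

$$
\inf_{\beta^*\in\mathcal B_L}P(\hat A=A_0)\le e^{-cn},\qquad
\inf_{\beta^*\in\mathcal B_L}P(\|\hat\beta-\beta^*\|^2\le cqd_*^2)\le e^{-cn}.
$$

**Remark 4.** The obstruction in part (2) is computational. Under (A3) and (A4), exhaustive search over models of the correct size is consistent for every finite $\kappa$ [Rahnama Rad (2011)].

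**Remark 5.** The threshold of the Lasso is obtained by replacing $M$ with the minimax risk of soft thresholding. In proportional dimension this is larger, and firm thresholding, the rule induced by MCP, recovers part of the difference [Donoho, Johnstone and Montanari (2013)]. Theorem 3.4 identifies the largest possible gain. In ultra-high dimension the two thresholds agree to first order. There, no penalty lowers the worst-case sample size of first-order methods below $(2+o(1))q\log(p/q)$.

### 3.3. Optimality of approximate message passing

The lower bound also holds on average over random coefficients. Let $\pi$ be a nondegenerate prior with compact support, and let $\mathrm{mmse}(v)$ be the Bayes risk for estimating $B\sim\pi$ from $B+\sqrt vZ_1$. Let $x_{\rm AMP}(\delta)$ be the largest solution of

$$
x=\sigma^2+\mathrm{mmse}(x/\delta).
$$

If $n/p\to\delta$ and the $\sqrt p\,\beta_j^*$ are independent draws from $\pi$, Bayes AMP comes arbitrarily close to this prediction error in a bounded number of iterations [Bayati and Montanari (2011)].

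**Theorem 3.5.** *In this setting, assume (A1) with $\Sigma=I$ and $\sigma$ fixed. For every $\delta$ outside a countable set and every $x<x_{\rm AMP}(\delta)$, there is $c>0$ such that, for large $n$, every procedure with at most $cn$ products satisfies $P\{\mathrm{PE}(\hat\beta)\le x\}\le e^{-cn}$.*

## 4. Revisiting local minima and tuning parameter selection

The usual response to multiple local minima is to try many initial values, penalties and tuning parameters, and then choose among the results. The exponential bounds above show that this cannot move the threshold.

**Corollary 4.1.** *In the setting of Theorem 3.2(1), 3.4(2) or 3.5, consider a prespecified family of at most $e^{cn/2}$ procedures, each within the stated budget. The same conclusion holds, with $e^{-cn/2}$ in place of $e^{-cn}$, for the event that at least one member succeeds.*

Each point of a computed solution path is the output of such a procedure, provided the work leading to it is within the budget. So when $\kappa>1$ there are coefficient vectors for which, with high probability, none of these paths contains the true model. No rule for choosing among their points can then find it, even one that knows $\beta^*$.

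Our results do not bound all polynomial-time algorithms, since such an algorithm may read the whole matrix. They assume Gaussian designs and a linear model, and the matching algorithm uses the model parameters, including $\Sigma$. Removing these restrictions remains open.

## 5. Proofs

Replacing $X$ by $X\Sigma^{-1/2}$, we assume $\Sigma=I$ and $\beta^*=\theta$. Appending zero coefficients, we assume $p\ge n$; a procedure can generate the extra columns, and a denoiser the extra coordinates.

We use Gaussian concentration for Lipschitz functions and Dudley's inequality. We also use that the singular values of an $m\times k$ standard Gaussian matrix, $m\ge k$, lie in $\sqrt m\pm(\sqrt k+u)$, with each side failing with probability at most $e^{-u^2/2}$. See Vershynin (2018).

Call step $t$ a *right step* if it computes $Xa_t$, and a *left step* if it computes $X^Tb_t$. By linearity we may take the $a_t$ orthonormal, and likewise the $b_t$. Let $\Pi_t$ and $\Xi_t$ project onto the orthogonal complements of the $a$'s and the $b$'s used in the first $t$ steps. The new information at step $t$ is

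$$
h_t=\Xi_{t-1}Xa_t\qquad\text{or}\qquad g_t=\Pi_{t-1}X^Tb_t,
$$

since the rest of the product is determined by earlier answers. Set $a_t=0$ and $h_t=0$ at left steps, and $b_t=0$ at right steps. Define

$$
\theta_t=\Pi_t\theta,\qquad \tau_t^2=\sigma^2+\|\theta_t\|^2,\qquad c_t=\langle a_t,\theta\rangle,
$$

$$
r_t=\Xi_t\Big(y-\sum_{j\le t}c_jh_j\Big),\qquad \xi_t=r_t/\tau_t^2,\qquad w_t=\langle b_t,\xi_{t-1}\rangle .
$$

For fixed $\theta$, the numbers $c_t$, $w_t$ and $\tau_t$ are determined before the answer at step $t$ arrives.

**Lemma 5.1.** *Fix $\theta$. On an enlarged probability space there are independent standard normal vectors $H_t\in\mathbb R^n$ and $G_t\in\mathbb R^p$, independent of everything before step $t$, such that $y=\tau_0H_0$ and the following hold.*

*(a) At a right step, $h_t=c_t\xi_{t-1}+(\tau_t/\tau_{t-1})\Xi_{t-1}H_t$.*

*(b) At a left step, $g_t=w_t\theta_{t-1}+S_t^{1/2}G_t$, where $S_t=\Pi_{t-1}-\theta_{t-1}\theta_{t-1}^T/\tau_{t-1}^2$.*

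*(c) The vector $\zeta_t=\xi_t+\sum_{j\le t}w_jb_j$ satisfies*

$$
\|\zeta_t\|^2=\|\xi_t\|^2+\sum_{j\le t}w_j^2,\qquad \zeta_t=\alpha_0H_0+\sum_{j=1}^t\alpha_j\Xi_{j-1}H_j,
$$

*where the $\alpha_j$ are predictable and $\sum_{j=0}^t\alpha_j^2=\tau_t^{-2}$.*

*(d) For every $\delta\in\mathbb R^t$,*

$$
\Big\|\Xi_t\sum_{j\le t}\delta_jh_j\Big\|\le\|\delta\|\Big\{\Big(\sum_{j\le t}c_j^2\|\xi_{j-1}\|^2\Big)^{1/2}+\|[H_1,\dots,H_t]\|_{\rm op}\Big\}.
$$

**Proof.** Write $\Xi_tX\Pi_t$ in an orthonormal basis of the range of $\Xi_t$. We claim that, given the first $t$ steps, its rows are independent. Each has the law of $u\sim N(0,\Pi_t)$ conditioned on $u^T\theta_t+e$ being the corresponding coordinate of $r_t$, where $e\sim N(0,\sigma^2)$ is independent of $u$. Equivalently, the block is Gaussian with mean $\xi_t\theta_t^T$ and row covariance $\Pi_t-\theta_t\theta_t^T/\tau_t^2$. This description does not depend on the basis.

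The claim holds at $t=0$. A left step reveals one row in a suitable basis and leaves the others unchanged. A right step reveals $u^Ta_{t+1}$ in each row. Before conditioning, this variable is independent of $\Pi_{t+1}u$, so subtracting $c_{t+1}u^Ta_{t+1}$ from the constraint gives the claim at time $t+1$.

Parts (a) and (b) follow, using $\tau_t^2=\tau_{t-1}^2-c_t^2$ and filling unused directions with fresh noise.

At a left step, $\xi_t=\xi_{t-1}-w_tb_t$. At a right step, $r_t=r_{t-1}-c_th_t$, so (a) gives

$$
\xi_t=\xi_{t-1}+\alpha_t\Xi_{t-1}H_t,\qquad \alpha_t=-\frac{c_t}{\tau_t\tau_{t-1}},\qquad \alpha_t^2=\tau_t^{-2}-\tau_{t-1}^{-2}.
$$

This proves (c), with $\alpha_0=1/\tau_0$ and $\alpha_t=0$ at left steps. Part (d) follows from (a), the identity $\Xi_t\Xi_{j-1}=\Xi_t$ and the Cauchy–Schwarz inequality. ∎

**Proof of Lemma 3.1.** Scale so that $\sigma=1$. Then $1\le\tau_t^2\le\Gamma$ and $1/v\le2n$. Add a final right step so that the output lies in the span of the $a_t$, and rename $T+1$ as $T$. This only changes $C$. Let

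$$
t^*=\min\{t:\tau_t^2\le x\}.
$$

If $\mathrm{PE}(\hat\beta)\le x$, then $t^*\le T$.

*Step 1: the total signal strength is at most $1/v$.* In the representation of $\zeta_t$ in Lemma 5.1(c), keep only the terms with $\tau_j^2>x$. This gives a martingale $\zeta_t^\circ$ that equals $\zeta_t$ for $t<t^*$. Its squared coefficients sum to at most $1/x$, so

$$
Ee^{\langle u,\zeta_T^\circ\rangle}\le e^{\|u\|^2/(2x)}\qquad\text{for all }u .
$$

Averaging over $u\sim N(0,\lambda xI_n)$ gives $E\exp(\lambda x\|\zeta_T^\circ\|^2/2)\le(1-\lambda)^{-n/2}$. By Doob's inequality with $\lambda=\eta/(1+\eta)$,

$$
P\Big(\max_t\|\zeta_t^\circ\|^2>1/v\Big)\le e^{-n\{\eta-\log(1+\eta)\}/2}\le e^{-\eta^2n/8}.
$$

Also, $\|[H_1,\dots,H_T]\|_{\rm op}\le3\sqrt n$ except with probability $e^{-n/2}$. Let $\mathcal G$ be the event that, for all $t\le T$ with $t<t^*$ and all $\delta$,

$$
\|\xi_t\|^2+\sum_{j\le t}w_j^2\le1/v,\qquad
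\Big\|\Xi_t\sum_{j\le t}\delta_jh_j\Big\|\le5\sqrt{\Gamma n}\,\|\delta\|. \tag{5.1}
$$

By Lemma 5.1(c) and (d), $P(\mathcal G^c)\le2e^{-\eta^2n/8}$.

*Step 2: a finite family of denoisers.* Put $\mu_t=c_t/\tau_{t-1}^2$ and $u_t=c_t^2/\tau_{t-1}^2$. On $\mathcal G\cap\{t^*=s\}$, with $1\le s\le T$, form

$$
\phi=(\tau_0^2,\ c,\ \mu,\ u,\ w/\sqrt n)\in\mathbb R^{4T+1},
$$

setting entries with index above $s$ to zero. Step $s$ is a right step, so $w_s=0$. Hence $\phi$ lies in the set defined by

$$
1\le\tau_0^2\le\Gamma,\quad \|c\|^2,\|\mu\|^2,\|u\|\le\Gamma,\quad 0\le u_t\le1-1/\Gamma,\quad \|w\|^2\le1/v .
$$

This set is contained in a ball of radius $3\Gamma$. Put $\omega^2=\eta T/(4n\Gamma^3)$, and choose an $\omega$-net inside the set with at most $(1+6\Gamma/\omega)^{4T+1}$ points.

For each $s$ and each net point $\bar\phi$ we define a denoiser. Given $z=\theta+\sqrt vZ$, it forms $Y_t=\bar w_tz+G_t'$ for $t\le T$, where $(G_t')$ is centered Gaussian with covariance $(I_T-v\bar w\bar w^T)\otimes I_p$. This is possible because $v\|\bar w\|^2\le1$. The $Y_t$ are then independent $N(\bar w_t\theta,I_p)$.

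The denoiser draws $y\sim N(0,\bar\tau_0^2I_n)$ and runs the procedure for $s-1$ steps. It answers a left step with $g_t=\Pi_{t-1}Y_t$, and a right step with

$$
h_t\sim N\big(\bar\mu_t\bar r_{t-1},\,(1-\bar u_t)\Xi_{t-1}\big),\qquad
\bar r_t=\Xi_t\Big(y-\sum_{j\le t}\bar c_jh_j\Big).
$$

Finally, it reads the procedure's next choice $a_s$ and outputs $\sum_{t\le s}\bar c_ta_t$. Let $Q$ be the law of this simulated transcript.

Let $E$ be the event that $t^*=s$, (5.1) holds for $t<s$, and $\|\phi-\bar\phi\|\le\omega$. For fixed $\theta$, it depends only on the transcript through step $s-1$. On $E$, the squared error of the output is at most

$$
\|\theta_s\|^2+\omega^2\le x-1+\eta. \tag{5.2}
$$

*Step 3: change of measure.* Let $P_t$ and $Q_t$ be the true and simulated conditional laws of the $t$th answer, where $t=0$ refers to $y$. They are nondegenerate Gaussians on the same subspace. Put

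$$
D_t=\log\int(dP_t/dQ_t)^2\,dQ_t\in[0,\infty].
$$

Successive conditioning gives $E_Q[(dP/dQ)^2e^{-\sum_{t<s}D_t}]\le1$. Therefore, if $\sum_{t<s}D_t\le D$ on $E$, the Cauchy–Schwarz inequality gives

$$
P(E)\le e^{D/2}Q(E)^{1/2}. \tag{5.3}
$$

For $N(\nu,S)$ against $N(0,I)$, with $0\prec S\prec2I$, the quantity $D_t$ equals

$$
-\tfrac12\log\det\{S(2I-S)\}+\nu^T(2I-S)^{-1}\nu .
$$

We apply this formula on $E$, where $\Gamma\omega\le1/2$. It gives $D_0\le n\omega^2$. At a left step, $S$ has one eigenvalue $\tau_{t-1}^{-2}$ and all others equal to one, so

$$
D_t\le\tfrac12\log\Gamma+\Gamma(w_t-\bar w_t)^2 .
$$

At a right step, the ratio of the variances differs from one by at most $\Gamma|u_t-\bar u_t|\le1/2$, so

$$
D_t\le n\Gamma^2(u_t-\bar u_t)^2+2\Gamma\|\mu_tr_{t-1}-\bar\mu_t\bar r_{t-1}\|^2 .
$$

By (5.1), $\|r_{t-1}\|^2\le2\Gamma^2n$ and $\|r_{t-1}-\bar r_{t-1}\|^2\le25\Gamma n\omega^2$. Using $\|\bar\mu\|^2\le\Gamma$, we get

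$$
\sum_t\|\mu_tr_{t-1}-\bar\mu_t\bar r_{t-1}\|^2\le54\Gamma^2n\omega^2 .
$$

Thus (5.3) holds with

$$
D=\tfrac T2\log\Gamma+111\Gamma^3n\omega^2\le\tfrac T2\log\Gamma+28T .
$$

Add the zero denoiser to the family to cover the case $t^*=0$. Let $N$ be the size of the family, and let $f$ be a uniformly random member. The events $E$ cover $\mathcal G\cap\{1\le t^*\le T\}$. Summing (5.3) and using (5.2) and concavity of the square root, we obtain

$$
P\{\mathrm{PE}(\hat\beta)\le x\}\le P(\mathcal G^c)+Ne^{D/2}P\{\|f(z)-\theta\|^2\le x-1+\eta\}^{1/2}.
$$

Finally, $Ne^{D/2}\le\{2n\Gamma/(\eta T)\}^{CT}$. ∎

The next lemma turns a small probability of success into a risk bound that is stable under perturbation of the input.

**Lemma 5.2.** *Let $\Theta$ be bounded and $0<\eta\le1/4$. Suppose that a randomized denoiser $f$ satisfies*

$$
P\{\|f(\theta+\sqrt vZ)-\theta\|^2\le\Delta\}\ge e^{-K}\qquad\text{for all }\theta\in\Theta .
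$$

*Then there is a denoiser $F$ such that, for each $\theta\in\Theta$, the loss $\|F(\cdot)-\theta\|$ is bounded by a $7\eta^{-2}$-Lipschitz function $\ell$ with*

$$
E\,\ell\big(\theta+\sqrt{(1-3\eta)v}\,Z\big)^2\le(1+\eta)\Delta+96\eta^{-3}(K+1)v .
$$

**Proof.** Take $v=1$, and project $f$ onto a ball containing $\Theta$. From one observation with noise variance $1-2\eta$, we can generate independent observations $z_1,z_2$ of $\theta$ with variances $1-\eta$ and $1/\eta$. The construction is that of the $Y_t$ above, and it applies because $(1-2\eta)\{(1-\eta)^{-1}+\eta\}\le1$.

Draw a list $f_i=f(z_1+\sqrt\eta Z_i)$, $i\ge1$, independently given $z_1$. Put $d_i=\|f_i-\theta\|$ and $\varrho=P(d_1^2\le\Delta\mid z_1)$.

Borell's (1982) inequality states the following. If $Z,Z'$ are standard normal vectors with correlation $r$, $\varphi\ge0$, $b<a<1$ and $r^2\le(1-a)/(1-b)$, then $\|E[\varphi(Z)\mid Z']\|_b\ge\|\varphi(Z)\|_a$. Apply it with $r^2=1-\eta$, $a=\eta/2$, $b=-\eta/2$, and $\varphi\in[0,1]$ the success probability of $f$ at $\theta+Z$. Since $\varphi^a\ge\varphi$, it gives $E\varrho^{-\eta/2}\le e^K$.

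Let $J$ be the first index with $d_J^2\le\Delta$. It is conditionally geometric with mean $1/\varrho$, so $EJ^{\eta/2}\le e^K$.

We now select from the list by penalized least squares, as in Birgé and Massart (2001). Let $\hat\imath$ minimize $\|z_2-f_i\|^2+\lambda\log i$, with $\lambda=24/\eta^2$. Put

$$
W=\sup_i\Big\{2\langle z_2-\theta,f_i-f_J\rangle-\tfrac\eta6\|f_i-f_J\|^2-\lambda\log i\Big\}.
$$

The Gaussian moment generating function gives $E[e^{\eta^2W/12}\mid\text{list}]\le\sum_ii^{-2}\le2$. Comparing the criterion at $\hat\imath$ and at $J$ gives

$$
(1-\eta/3)d_{\hat\imath}^2\le(1+\eta/3)\Delta+\lambda\log J+W,
$$

where $\lambda\log J+W\ge0$. Put $b_0=\eta^3/96$ and $\psi=b_0\{d_{\hat\imath}^2-(1+\eta)\Delta\}_+$. Then $\psi\le(\eta/2)\log J+2b_0W$ and $2b_0\le\eta^2/12$, so

$$
Ee^\psi\le2e^K. \tag{5.4}
$$

Let $F(z)$ be the mean of $f_{\hat\imath}$ when this construction is applied to $z+\sqrt\eta Z$. Write $E_z$ for the corresponding expectation, and put $\Lambda(z)=\log E_ze^\psi$. Jensen's inequality and the Donsker–Varadhan inequality give, for all $z,z'$,

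$$
b_0\{\|F(z')-\theta\|^2-(1+\eta)\Delta\}\le E_{z'}\psi\le\Lambda(z)+\|z-z'\|^2/(2\eta).
$$

Since $(2\eta b_0)^{-1/2}\le7\eta^{-2}$, the function

$$
\ell(z)=\sup_{z'}\{\|F(z')-\theta\|-7\eta^{-2}\|z-z'\|\}
$$

satisfies $\ell(z)^2\le(1+\eta)\Delta+\Lambda(z)/b_0$. It is $7\eta^{-2}$-Lipschitz and bounds the loss. For $z\sim N(\theta,(1-3\eta)I_p)$, (5.4) and Jensen's inequality give $E\Lambda(z)\le K+1$. ∎

We next analyze the algorithm of Section 2.3.

**Lemma 5.3.** *Let $0<\eta\le1/4$, $x_0\ge\sigma^2\Gamma$, $x_t=(1-\eta)^tx_0$ and $v_t=(1+\eta)x_t/n$. Suppose that, for each $t<k$ and $\theta\in\Theta$, the loss $\|F_t(\cdot)-\theta\|$ is bounded by an $L_0$-Lipschitz function $\ell_t$ with*

$$
\sigma^2+E\ell_t(\theta+\sqrt{v_t}Z)^2\le(1-\eta)^2x_t. \tag{5.5}
$$

*If $n\ge Ck^4$, then $\mathrm{PE}(\hat\theta_k)\le x_k$ with probability at least $1-e^{-cn/k^3}$. Here $c$ and $C$ depend only on $\eta$ and $L_0$.*

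**Proof.** Apply Lemma 5.1 to the main block of $m$ rows, treating the calibration blocks and the $Z_t$ as internal randomness. We index by rounds: $\theta_t,\tau_t,\xi_t,\zeta_t$ are the values just before the left step of round $t$, and $w_t,S_t,G_t$ belong to that step.

Let $\iota=\iota_0/k$, where $\iota_0=\iota_0(\eta,L_0)$ is small. When $n\ge Ck^4$, the following events hold together with probability at least $1-e^{-cn/k^3}$.

(i) For all $t$, $\|\tilde\theta_t-(\theta-\theta_t)\|\le\iota\tau_t$ and $|\tilde\tau_t^2/\tau_t^2-1|\le\iota$. Indeed, block $t$ is independent of the current $U$. It is a Gaussian regression in dimension at most $k$, with noise variance $\tau_t^2$ and order $n/k$ rows.

(ii) The singular values of $[H_0,\dots,H_{2k}]$ lie in $(1\pm\iota)\sqrt m$. The vectors $(I-\Xi_{j-1})H_j$ and $G_t-S_t^{1/2}G_t$ all have norm at most $\iota\sqrt m$. Each of them is a contraction of a standard Gaussian vector in a predictable subspace of dimension at most $k+1$.

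(iii) Let $\mathbf G$ be the Gaussian matrix with columns $G_t,Z_t$, $t<k$. For all $t$ and all unit vectors $\omega$,

$$
\ell_t(\theta+\sqrt{v_t}\,\mathbf G\omega)\le E\ell_t(\theta+\sqrt{v_t}Z)+L_0\iota\sqrt{nv_t}.
$$

To verify (iii), take unit vectors $\omega,\omega'$ and condition on $\mathbf G(\omega+\omega')$. The difference of the two values of $\ell_t$ then has mean zero by symmetry. It is a Lipschitz function of the independent vector $\mathbf G(\omega-\omega')$, and so is sub-Gaussian with scale $L_0\sqrt{v_t}\|\omega-\omega'\|$. Dudley's inequality bounds the expected supremum by $E\ell_t+CL_0\sqrt{kv_t}$. Gaussian concentration for the supremum gives (iii).

On these events, Lemma 5.1(c) gives $\|\zeta\|=(1\pm C\iota\sqrt k)\sqrt m/\tau$ after every step. Hence $|c_j|\,\|\xi_{j-1}\|\le2\sqrt m$ at every right step $j$. Lemma 5.1(d) and (i) now give

$$
\|\tilde\xi_t-\xi_t\|\le C\iota\sqrt{km}/\tau_t. \tag{5.6}
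$$

The same bound holds for $|\tilde w_t-w_t|=|\langle b_t,\tilde\xi_t-\xi_t\rangle|$ and for $|\tilde w_t-\|\xi_t\||$. Since $\|\zeta_t\|^2=\sum_{j<t}w_j^2+\|\xi_t\|^2$ and $\tau_t$ is nonincreasing,

$$
\gamma_t=(1\pm C\iota k)\,m/\tau_t^2. \tag{5.7}
$$

By Lemma 5.1(b), $g_j+\tilde w_j\tilde\theta_j=\tilde w_j\theta+G_j+e_j$, where

$$
e_j=(w_j-\tilde w_j)\theta_j+\tilde w_j\{\tilde\theta_j-(\theta-\theta_j)\}+(S_j^{1/2}G_j-G_j).
$$

By (i), (ii) and (5.6), $\|e_j\|\le C\iota\sqrt{km}$.

Suppose inductively that $\tau_t^2\le x_t$, which is true at $t=0$. Since $m\ge(1-\eta/4)n$, (5.7) gives $\gamma_t^{-1}\le v_t$. Consequently,

$$
z_t=\theta+\sqrt{v_t}\,\mathbf G\omega+e
$$

for a unit vector $\omega$, with $\|e\|\le\gamma_t^{-1}\sum_{j\le t}\tilde w_j\|e_j\|\le C\iota k\sqrt{x_t}$. By (iii),

$$
\|\hat\theta_{t+1}-\theta\|\le E\ell_t(\theta+\sqrt{v_t}Z)+CL_0\iota_0\sqrt{x_t}.
$$

For small $\iota_0$, (5.5) gives $\mathrm{PE}(\hat\theta_{t+1})\le x_{t+1}$. As $\hat\theta_{t+1}$ is added to $U$, we also have $\tau_{t+1}^2\le x_{t+1}$. This completes the induction. ∎

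**Proof of Theorem 3.2.** Put $\eta=\epsilon/20$.

(1) Suppose that the success probability exceeds $e^{-cn}$ for every $\theta\in\Theta$, where $c\le\eta^2/16$. For $n\ge C$, Lemma 3.1 gives a denoiser at noise variance $v=x/\{(1+\eta)n\}$ whose squared error is at most $x-\sigma^2+\eta\sigma^2$ with probability at least $e^{-K}$, where

$$
K=2cn+2\log2+2CT\log\{2n\Gamma/(\eta T)\}.
$$

Since $T\le cn/\log(2\Gamma)$, we can make $96\eta^{-3}(K+1)/n\le\eta$ by taking $c$ small and $n$ large, in terms of $\epsilon$ alone. Also, $(1-3\eta)v\ge(1-\epsilon)x/n$. Lemma 5.2 then yields

$$
\Psi((1-\epsilon)x)\le\sigma^2+(1+\eta)(x-\sigma^2+\eta\sigma^2)+\eta x<(1+\epsilon)x,
$$

a contradiction.

(2) Let $k=\lceil\eta^{-1}\log(2\Gamma)\rceil$ and $x_t=(1-\eta)^{t-k}x$, so that $x_0\ge\sigma^2\Gamma$. Put $v=v_t/(1-3\eta)$, which is at most $(1+\epsilon)x_t/n$. Choose a denoiser with maximum risk at most $\bar R=R(v)+\eta\sigma^2$ at this noise variance. By Markov's inequality, its squared error is at most $(1+\eta)\bar R$ with probability at least $\eta/2$. Lemma 5.2 supplies $F_t$ and $\ell_t$ with

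$$
\sigma^2+E\ell_t^2\le(1+\eta)^3\Psi((1+\epsilon)x_t)+Cx_t/n\le(1-\eta)^2x_t
$$

for $n\ge C$. Now apply Lemma 5.3. ∎

For sparse regression we need classical facts about normal means in the following form.

**Lemma 5.4.** *Assume (A3). For each $\eta>0$ there is $L_0$ such that the following hold at unit noise variance for large $n$.*

*(a) Some coordinatewise $L_0$-Lipschitz denoiser has risk at most $(1+\eta)n^*$ at every $q$-sparse vector.*

*(b) The minimax risk over $q$-sparse vectors whose nonzero entries have modulus in $[L_0^{-1},L_0]\sqrt{n^*/q}$ is at least $(1-\eta)n^*$.*

**Proof.** If $\epsilon_0=0$, then $n^*\sim2q\log(p/q)$ and both parts are standard [Johnstone (2019), Chapter 8]. Soft thresholding at $\sqrt{2\log(p/q)}$ gives (a). The prior with one spike of height $(1-o(1))\sqrt{2\log(p/q)}$ in each of $q$ blocks gives (b). So suppose that $\epsilon_0>0$.

For (a), take a nearly minimax scalar rule $f_0$ for a sparsity fraction slightly above $\epsilon_0$. Its risk function is bounded. The smoothed rule $f_1(z)=Ef_0(z+\sqrt\delta Z_1)$ has no larger risk at noise variance $1-\delta$. Its derivative is

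$$
f_1'(z)=\delta^{-1/2}E[\{f_0(z+\sqrt\delta Z_1)-z\}Z_1].
$$

This is bounded, because the $N(z,\delta)$ density is at most $\delta^{-1/2}$ times the $N(z,1)$ density. Rescale $f_1$ to unit variance and take $\delta$ small.

For (b), take a prior with $\pi(\{0\})>1-\epsilon_0$ and Bayes risk close to $M(\epsilon_0)$. Move to zero the mass outside $\{1/L\le|b|\le L\}$. For large $L$, this is a small change in total variation.

The Bayes risk is continuous in total variation. Indeed, a Bayes rule differs from the identity by $-E[Z_1\mid B+Z_1]$, which has fourth moment at most $3$. Clipping this difference at level $K$ adds at most $3/K^2$ to the Bayes risk and bounds the risk function by $2K^2+2$.

Independent draws from the modified prior are $q$-sparse with probability tending to one. After clipping the estimator to $[-L,L]$, the loss per coordinate is bounded, so conditioning on sparsity changes the risk by $o(p)$. This gives (b). ∎

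**Proof of Corollary 3.3.** By Lemma 5.4(a), $\Psi(u)\le\sigma^2+(1+\eta)(n^*/n)u$ for all $u$. By Lemma 5.4(b), $\Psi(u)\ge\sigma^2+(1-\eta)(n^*/n)u$ whenever $\rho\sigma^2\ge L_0^2(n^*/n)u$. Apply Theorem 3.2 with $\eta$ and $\epsilon$ small. ∎

**Proof of Theorem 3.4.** Since $n\asymp n^*\asymp q\log(ep/q)$, we have $\log p=o(n)$. Also $q\log p/n$ is bounded below and is $O(\log q)$. In particular, (A4) gives $qd_*^2\succ\sigma^2$.

(1) Fix a small $\eta$. Reserve $n_1=\lfloor\eta n\rfloor$ rows and run the algorithm on the other $n'=n-n_1$. Use $F_t(z)=\sqrt{v_t}f(z/\sqrt{v_t})$, with $f$ from Lemma 5.4(a). Take the final level to be

$$
x_k=n_1d_*^2/(K\log p),
$$

where $K$ is a large constant. By (A4), $x_k\succ\sigma^2$.

The loss of $F_t$ is $L_0$-Lipschitz. Since $\kappa<1$, its risk is at most $(1+\eta)^2(n^*/n')x_t\le(1-4\eta)x_t$. Thus (5.5) holds for large $n$. Because $\sigma^2\Gamma/x_k=O(\log q)$, we may take $k=O(\log\log q)$. By Lemma 5.3, $\mathrm{PE}(\hat\theta_k)\le x_k$ with probability tending to one.

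As in Ndaoud and Tsybakov (2020), finish by computing

$$
z=\hat\theta_k+X_1^T(y_1-X_1\hat\theta_k)/n_1
$$

on the reserved rows $(X_1,y_1)$. Given $\hat\theta_k$, each $z_j-\beta_j^*$ is an average of $n_1$ independent centered products of two Gaussian variables, with variances $1$ and $\mathrm{PE}(\hat\theta_k)$. By Bernstein's inequality, with probability tending to one,

$$
\|z-\beta^*\|_\infty\le C\sqrt{x_k\log p/n_1}<d_*/2 .
$$

So $\hat A=\{j:|z_j|>d_*/2\}$ equals $A_0$.

(2) Choose $\eta$ and $\epsilon$ with $(1-\eta)(1-\epsilon)\kappa>1+\epsilon$. Put

$$
L=L_0^2,\qquad v=L_0^2qd_*^2/n^*,\qquad x=nv/(1-\epsilon).
$$

Lemma 5.4(b), rescaled, gives $R(v)\ge(1-\eta)vn^*$ for $\mathcal B_L$. Hence $\Psi((1-\epsilon)x)\ge(1+\epsilon)x$ for large $n$. Since $x\asymp qd_*^2\succ\sigma^2$ and $\log(2\Gamma)\asymp\log(qd_*^2/\sigma^2)$, Theorem 3.2(1) gives the bound for estimation.

Given a selected model $\hat A$, append a constant number of gradient steps for least squares on $\hat A$, starting at zero. By (A4), this at most doubles the budget for large $n$. Since $\liminf n/q>1$, except with probability $e^{-c'n}$ the singular values of $X_{A_0}/\sqrt n$ are bounded above and away from zero, and $\|\varepsilon\|^2\le4n\sigma^2$.

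On this event, if $\hat A=A_0$, the gradient steps converge geometrically to the oracle estimator, whose squared error is $O(\sigma^2)$. A constant number of them therefore gives $\mathrm{PE}\le x$. The bound for selection follows from Theorem 3.2(1) after reducing $c$. ∎

**Proof of Theorem 3.5.** The function $x_{\rm AMP}$ is nonincreasing, and so is continuous outside a countable set. At a continuity point $\delta$, choose $\delta'>\delta$ with $x'=x_{\rm AMP}(\delta')>x$. Since mmse is strictly increasing, $\sigma^2+\mathrm{mmse}(x'/\delta)>x'$. Hence, for small $\eta$, large $n$ and $v=x'/\{(1+\eta)n\}$,

$$
\mathrm{mmse}(pv)\ge x'-\sigma^2+\eta\sigma^2+\eta .
$$

Let $f$ be any denoiser, and clip its coordinates to the convex hull of the support of $\theta_j$. Given $z=\theta+\sqrt vZ$, the $\theta_j$ are independent. The losses $p(f_j-\theta_j)^2$ are bounded and have conditional means at least $p\,\mathrm{Var}(\theta_j\mid z_j)$. These last variables are bounded and independent, with mean $\mathrm{mmse}(pv)$. Two applications of Hoeffding's inequality give

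$$
P\{\|f(z)-\theta\|^2\le x'-\sigma^2+\eta\sigma^2\}\le2e^{-c'p}.
$$

Now integrate Lemma 3.1, at level $x'$, over the prior, using concavity of the square root. Here $\Gamma$ is bounded. For $T\le cn$, the prefactor is at most $\exp\{C'c\log(1/c)\,n\}$, and taking $c$ small completes the proof. ∎

**Proof of Corollary 4.1.** Running a uniformly random member of the family is itself a procedure within the budget. Its success probability is at least $e^{-cn/2}$ times the probability that some member succeeds. ∎
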